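\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Hil}{\mathfrak H}
\newcommand{\KK}{\mathfrak K}
\newcommand{\Fock}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\Nex}{\mathcal N_{\rm ex}}
\newcommand{\cR}{\mathcal R}
\newcommand{\PF}{\Psi_{\rm F}}
\newcommand{\bp}{{\mathbf p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\iden}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
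\newcommand{\wick}[1]{\mathopen{:}#1\mathclose{:}}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\erf}{erf}

\title[Screened Jellium to all orders]{The Ground-State Energy of\\ Screened Jellium to All Orders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The weak-coupling expansion of the electron gas is obtained by perturbing the free Fermi gas, which has no spectral gap. We justify this expansion to all orders for smooth, radial, repulsive and rapidly decaying interactions, in three dimensions as in any other. With the thermodynamic limit taken first, the ground-state energy per unit volume satisfies
\[
e(\lambda)=e_0+e_1\lambda+\dots+e_M\lambda^M+\mathcal O(\lambda^{M+1})
\]
for every $M$, where $e_n$ is the sum of Goldstone's linked diagrams of order $n$. The correlation functions of the ground states also have complete expansions, and the Fermi surface is sharp to every order in $\lambda$. The main tool is a volume-independent bound on the operator norm of fermionic Feynman graphs. The unscreened Coulomb potential is not covered.
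\end{abstract}

\maketitle

\section{Introduction}

The energy per unit volume of the homogeneous electron gas is the input of the local density approximation~\cite{LLS20,Mie}. It can be defined through Jellium~\cite{LN} or through the uniform electron gas (UEG)~\cite{LLS18}, and Csirik~\cite{Csi} has shown that the two definitions agree. Much less is known about their common value. High density means weak coupling after a rescaling, and in this regime Graf and Solovej~\cite{GS} justified first-order perturbation theory. The further terms used in practice come from diagrammatic computations~\cite{Gol,GB,CM}.

Two difficulties separate these computations from a theorem. One is the long range of the Coulomb potential, which forces a resummation. The other is present for every interaction. In infinite volume the free Fermi gas has no gap, individual diagrams diverge at the Fermi surface, and the true ground state is expected to be a superconductor at arbitrarily weak coupling~\cite{KL65}. The question whether Goldstone's series~\cite{Gol} describes the ground-state energy was raised by Kohn and Luttinger~\cite{KL60}. For isotropic systems, Luttinger and Ward~\cite{LW} answered it at the level of formal power series.

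Here we overcome the second difficulty. Consider fermions of fixed density on a torus of side $L$ in dimension $d\ge1$, with pair potential $\lambda v$, where $v\ge0$ is a radial Schwartz function. Let $E_L(\lambda)$ be the ground-state energy, and let $e(\lambda)$ be any limit point of $L^{-d}E_L(\lambda)$ as $L\to\infty$. Theorem~\ref{thm:main} states that the sum $e_n$ of the linked diagrams of order $n$ is finite and that, for every $M$,
\[
\boxed{e(\lambda)=\sum_{n=0}^Me_n\lambda^n+\mathcal O(\lambda^{M+1}).}
\]
Theorem~\ref{thm:states} describes the ground states with the same precision.

Earlier rigorous work follows two lines. In the first, Feldman and Trubowitz~\cite{FT} proved that the renormalized perturbation series is finite order by order. Convergent expansions were then constructed in one dimension~\cite{BGPS} and in two dimensions, the latter either above an exponentially small temperature~\cite{DR,BGM} or for asymmetric Fermi curves~\cite{FKT}. The two-dimensional proofs count angular sectors of the Fermi curve, and this counting fails in three dimensions. There, convergent expansions were obtained for a single scale~\cite{MR} and for the contributions that need no renormalization~\cite{DMR}.

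The second line is variational. It has reached second order in the scattering length for the dilute gas~\cite{GHNS}, and the random phase approximation in the mean-field regime at fixed volume~\cite{BNPSS,CHN}. An upper bound at the level of the random phase approximation was recently proved in the thermodynamic limit~\cite{BLPS}. To our knowledge, the expansion of the three-dimensional Fermi gas in the thermodynamic limit had not been justified beyond second order.

We use neither sectors nor a convergent expansion. We bring the Hamiltonian to a normal form by finitely many unitary transformations, and we estimate the resulting operators by a bound on Feynman graphs whose external legs are fermion fields (Theorem~\ref{thm:network}).

\vspace{.3em}
\noindent\emph{Organization of the paper.} Section~\ref{sec:setting} defines the model and its perturbation series. The results and the plan of the proof are in Section~\ref{sec:main}. Section~\ref{sec:proofs} contains the proofs, except for the removal of an ultraviolet cutoff, which is done in Appendix~\ref{sec:UV}.

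\section{Setting}\label{sec:setting}

\subsection{Notation}

Fix the dimension $d\ge1$, the number $q\ge1$ of spin states, and a radial Schwartz function $v\ge0$ on $\RR^d$. Put $\hat v(k)=\int v(x)e^{-ik\cdot x}\dd x$. Let $\TT=\RR^d/L\ZZ^d$ and $\TT^*=(2\pi/L)\ZZ^d$. We write $\Hil^n=\bigwedge^nL^2(\TT;\CC^q)$ and $\Fock=\bigoplus_n\Hil^n$, and $\cN$ is the number operator. A \emph{mode} is a pair $\bp=(p,s)\in\TT^*\times\{1,\dots,q\}$, and $a^*_\bp$ creates the corresponding normalized plane wave.

We choose the unit of length so that the Fermi momentum is $1$, and set
\[
\xi(p)=|p|^2-1,\qquad N=q\,\#\{p\in\TT^*:|p|\le1\},\qquad\rho_0=\lim_{L\to\infty}N/L^d.
\]
The Fermi sea $\PF\in\Hil^N$ is the Slater determinant of the modes with $|p|\le1$. Put $c_\bp=a_\bp$ if $|p|>1$ and $c_\bp=a_\bp^*$ if $|p|\le1$, so that $c_\bp\PF=0$. The energy and the number of the excitations are
\[
T=\sum_\bp|\xi(p)|\,c_\bp^*c_\bp,\qquad\Nex=\sum_\bp c_\bp^*c_\bp .
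\]

\subsection{Screened Jellium}

Let $v_L$ be the periodization of $v$. For $0\le\lambda\le1$, define
\[
H=\sum_j(-\Delta_{x_j})+\lambda V,\qquad V=\sum_{j<k}v_L(x_j-x_k),\qquad\boxed{E_L(\lambda)=\inf\operatorname{spec}H|_{\Hil^N}.}
\]
On $\Fock$ we have $H=E_L(0)+(\cN-N)+T+\lambda V$.

A uniform neutralizing background adds the constant $-\lambda\hat v(0)N^2/(2L^d)$ to $H$. Averaging a ground state over translations makes its density constant. Hence, up to this explicit constant, $E_L(\lambda)$ is both the Jellium energy and the UEG energy on the torus.

In physical units, the kinetic energy $-\hbar^2\Delta$ and the interaction $k_{\rm F}v(k_{\rm F}x)$ give $\lambda=(\hbar^2k_{\rm F})^{-1}$. The Coulomb gas corresponds to $v(x)=|x|^{-1}$. An example within our class is its screened and softened version $v(x)=(\erf(b|x|)-\erf(a|x|))/|x|$, with $0<a<b$.

\subsection{Goldstone's series}\label{sec:goldstone}

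For $\eta>0$, the Fermi sea is the simple ground state of $T+\eta\Nex$. At fixed $L$, the lowest eigenvalue of $H+\eta\Nex$ on $\Hil^N$ is therefore analytic near $\lambda=0$. Let $E^\eta_{L,n}$ be its Taylor coefficients. The linked-cluster theorem~\cite{Gol} is the algebraic identity
\begin{equation}\label{eq:goldstone}
E^\eta_{L,n}=\Big\langle\PF,V\Big(\frac{-1}{T+\eta\Nex}V\Big)^{n-1}\PF\Big\rangle_{\rm linked},\qquad n\ge1.
\end{equation}
On the right, one expands by Wick's theorem and keeps the connected graphs. These have $n$ ordered vertices and $2n$ lines. Each resolvent is replaced by the inverse of $\sum(|\xi(p)|+\eta)$, where the sum is over the lines passing its position.

Each graph equals $L^d$ times a Riemann sum in $n+1$ independent momenta. Every closed fermion line contains a hole, with $|p|\le1$. Thus all momenta are at most $1+2\sum|k_i|$, where $k_1,\dots,k_n$ are the arguments of the factors $\hat v$. It follows that, for every $b$, the summand is bounded by
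\begin{equation}\label{eq:summand}
C_{n,b}\,\eta^{1-n}\big(1+\max_{\rm lines}|p|\big)^{-b}.
\end{equation}
Consequently the limit
\[
g_n(\eta)=\lim_{L\to\infty}L^{-d}E^\eta_{L,n}
\]
exists. It is the sum of the infinite-volume linked diagrams of order $n$, with denominators regularized by $\eta$.

\section{Main result: perturbation theory is asymptotic to all orders}\label{sec:main}

\begin{theorem}[Energy]\label{thm:main}
For every $n\ge0$, the limit $e_n=\lim_{\eta\downarrow0}g_n(\eta)$ exists and is finite. For every $M\ge1$ there is $C=C(d,q,v,M)$ such that
\begin{equation}\label{eq:main}
\limsup_{L\to\infty}\bigg|\frac{E_L(\lambda)}{L^d}-\sum_{n=0}^Me_n\lambda^n\bigg|\le C\lambda^{M+1}\qquad\text{for all }0\le\lambda\le1.
\end{equation}
\end{theorem}

The term $e_0$ is the Thomas--Fermi energy, and $e_1$ is the sum of the direct and exchange energies. The next coefficient is
\[
e_2=-\frac12\int_{|p|,|p'|\le1<|p+k|,|p'-k|}\frac{q^2\hat v(k)^2-q\,\hat v(k)\hat v(p-p'+k)}{|p+k|^2+|p'-k|^2-|p|^2-|p'|^2}\,\frac{\mathrm dp\dd p'\dd k}{(2\pi)^{3d}}.
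\]

To describe the ground states, take $f_1,\dots,f_{2k}:\RR^d\to\CC^q$ with Fourier transforms in $C_c^\infty$. Let $f_{i,x}$ be the periodization of $f_i(\cdot-x)$, and put
\[
O=\int_\TT a^*(f_{1,x})\cdots a^*(f_{k,x})\,a(f_{k+1,x})\cdots a(f_{2k,x})\dd x.
\]
Let $\cN_s$ be the number of particles with spin $s$.

\begin{theorem}[Ground states]\label{thm:states}
Let $\kappa,r>0$. There is $\lambda_0>0$ such that, for $0<\lambda\le\lambda_0$ and all sufficiently large $L$, every normalized ground state $\Psi\in\Hil^N$ of $H$ has the following properties.
\begin{enumerate}[(i)]
\item (Fermi surface) All but at most $\lambda^rL^d$ modes satisfy
\[
\big|\langle\Psi,a_\bp^*a_\bp\Psi\rangle-\iden_{\{|p|\le1\}}\big|\le\lambda^{2-\kappa}.
\]
\item (Polarization) $\langle\Psi,|\cN_s-N/q|\,\Psi\rangle\le\lambda^rL^d$ for every $s$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(iii)] (Correlation functions) For every $O$ as above there are numbers $o_n$ such that, for every $M$ and $0<\lambda\le1$,
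\[
\limsup_{L\to\infty}\,\sup_\Psi\bigg|\frac{\langle\Psi,O\Psi\rangle}{L^d}-\sum_{n=0}^Mo_n\lambda^n\bigg|\le C_{M,O}\,\lambda^{M+1}.
\]
The supremum is over the normalized ground states.
\end{enumerate}
\end{theorem}

\begin{remark}[Fermi surface]
By~(i), the momentum distribution falls from nearly $1$ to nearly $0$ at the free Fermi momentum, at a resolution finer than any power of $\lambda$. This is the picture predicted by Luttinger~\cite{Lut}. For $d\ge2$, pairing is expected to smooth out the jump on an exponentially small scale~\cite{KL65}. Part~(iii) shows that no such effect is visible in the averaged correlation functions at any finite order.
\end{remark}

\begin{remark}[What is not proved]
The theorems do not apply to $v(x)=|x|^{-1}$. Smoothness of $v$ is used to remove large momenta, and decay is used to start the induction over scales. For the Coulomb tail in three dimensions $e_2$ is infinite, and we do not treat the resummation of~\cite{GB}.
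\end{remark}

\subsection{Strategy of the proof}

After cutting off momenta above a small power of $1/\lambda$, we construct a unitary $U$ and a polynomial $P$ such that, on $\Hil^N$,
\[
U^*HU=P(\lambda)+T+Q+\mathcal O(\lambda^{M+1/2}L^d),\qquad\pm Q\le\tfrac12T.
\]
This gives the upper and the lower bound at once.

\medskip
\noindent\emph{The unitary} is a product of one factor for each dyadic distance $\eps$ from the Fermi surface. Each factor removes the terms that change $T$ by an amount comparable to $\eps$, as in the similarity renormalization of G{\l}azek--Wilson and Wegner~\cite{GW,Weg}. What remains either involves only modes closer to the Fermi surface and is passed to the next step, or both creates and annihilates excitations of energy $\gtrsim\eps$ and is put into $Q$. The power counting and the subtraction of the self-energy on the Fermi surface follow~\cite{FT}.

\medskip
\noindent\emph{The operator bound} is the main point. The terms of $Q$ are Feynman graphs with field operators on their external legs. Their lines are oscillating kernels of range $1/\eps$, and taking absolute values loses powers of $\eps$. Theorem~\ref{thm:network} uses only the $L^2$ operator norm of each line. For graphs without fields, bounds of this type were proved by Mingo and Speicher~\cite{MS}, whose ordering argument we adapt. The obstruction is a subgraph attached by a single line. Such a subgraph carries an odd number of fermion fields, so we can use $\|Y\|^2\le\|YY^*+Y^*Y\|$. The anticommutator is a larger graph, but its obstructions are smaller, and this closes an induction. Anticommutators of odd operators also play a central role in~\cite{Has,CHN,GHNS}.

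\medskip
\noindent\emph{The change of scale} requires that an interaction become weaker when it is restricted to a thinner shell. We obtain this by cutting space into cubes and coloring them at random (Lemma~\ref{lem:rescale}). The idea of a random partition comes from the paving of matrices~\cite{BT}.

\section{Proofs}\label{sec:proofs}

Fix $M\ge1$. Constants $C$ may depend on $d,q,v,M$, on the degrees of the polynomials and the sizes of the graphs involved, and on the exponents $a,b$ below. They do not depend on $L$, $\lambda$, $\eta$, the cutoffs or the scales.

\subsection{Basic facts}

Choose an even $\chi\in C_c^\infty((-1,1))$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For $\Lambda\ge4$ put $\chi_0(p)=\chi(|p|/\Lambda)$. Functions of $p$ act as Fourier multipliers. Define $V_\Lambda$ and $H_\Lambda$ by replacing the two-body operator $v_L$ with $(\chi_0\otimes\chi_0)v_L(\chi_0\otimes\chi_0)$. The next lemma is proved in Appendix~\ref{sec:UV}.

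\begin{lemma}[Ultraviolet cutoff]\label{lem:UV}
There is $\Lambda_0$ such that the following holds for every $b\ge1$, $\Lambda\ge\Lambda_0$, $0\le\lambda\le1$ and $L\ge L_0(b)$. We have $H_\Lambda\ge E_L(\lambda)$ on $\Hil^N$, and every normalized ground state $\Psi$ of $H$ satisfies
\[
\langle\Psi,H_\Lambda\Psi\rangle\le E_L(\lambda)+C\Lambda^{-b}L^d.
\]
\end{lemma}

Let $\KK=L^2(\TT\times\{1,\dots,q\}\times\{+,-\})$, and for $F\in\KK$ put
\[
\psi(F)=\sum_s\int_\TT\big(F(x,s,+)\,a^*_{x,s}+F(x,s,-)\,a_{x,s}\big)\dd x.
\]
Then $\|\psi(F)\|\le\|F\|$, and $\psi(F)^*=\psi(F^\dagger)$ for an antiunitary map $F\mapsto F^\dagger$. The bilinear forms
\begin{align*}
\mathsf A(F,G)&=\{\psi(F),\psi(G)\}=\sum_{s,\sigma}\int_\TT F(x,s,\sigma)\,G(x,s,-\sigma)\dd x,\\
\mathsf C(F,G)&=\langle\PF,\psi(F)\psi(G)\PF\rangle
\end{align*}
have norm at most $1$, and $\mathsf A=\mathsf C+\mathsf C^t$.

The normalized plane waves $u_{p,s,\sigma}$ form a basis of $\KK$. Each $\psi(u_{p,s,\sigma})$ is one of the operators $c^*$ or one of the operators $c$. We call it a \emph{creator} or an \emph{annihilator} of energy $|\xi(p)|$. Let $\KK_\Lambda$ be the span of the plane waves with $|p|\le\Lambda$, and let $D=\dim\KK_\Lambda\le C(\Lambda L)^d$.

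For $K\in\KK_\Lambda^{\otimes m}$, the Wick product $\wick K$ is obtained by applying $\psi$ to each tensor factor, or \emph{leg}, and moving the creators to the left with the sign of the permutation. A \emph{field polynomial} is a finite sum
\[
W=\sum_{m\text{ even}}\wick{W^{(m)}}
\]
with antisymmetric \emph{kernels} $W^{(m)}\in\KK_\Lambda^{\otimes m}$. Its constant term is $W^{(0)}=\langle\PF,W\PF\rangle$. Its \emph{monomials} are the nonzero terms of its expansion in plane waves.

For a monomial, let $\omega_+$ and $\omega_-$ be the total energies of its creators and of its annihilators. Its \emph{frequency} is
\[
\omega=\omega_+-\omega_-=\sum_i\sigma_i\,\xi(p_i).
\]
We write $f(\omega)W$ for the result of multiplying each monomial by $f(\omega)$. In particular $[T,W]=\omega W$, and frequencies add under multiplication.

An $L$-dependent field polynomial is \emph{smooth} if the plane-wave coefficients of its kernels have the form
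\[
L^{d-md/2}\,\delta_{p_1+\dots+p_m,0}\;k_L(p_1,\dots,p_m).
\]
Here the $k_L$ are smooth functions on $\{\sum p_i=0\}$, supported in $\{\max|p_i|\le\Lambda\}$, which converge uniformly with all derivatives as $L\to\infty$. The indices $s_i,\sigma_i$ are suppressed. A smooth field polynomial is \emph{isotropic} if the limits are $O(d)$-invariant and the kernels are invariant under the unitary group $U(q)$ of the spin space. It then commutes with every $\cN_s$. The interaction $V_\Lambda$ is isotropic.

\begin{lemma}[Commutators]\label{lem:wick}
Let $K,K'$ be antisymmetric kernels of even degree. The kernels of $[\wick K,\wick{K'}]$ are linear combinations, with coefficients depending only on the degrees, of antisymmetrized tensors of the following form. In $K\otimes K'$, contract $r\ge1$ legs of $K$ with $r$ legs of $K'$, using $\mathsf A$ for one pair and $\mathsf C$ or $\mathsf C^t$ for the others. Commutators preserve smoothness and isotropy.
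\end{lemma}

\begin{proof}
By Wick's theorem, $\wick K\,\wick{K'}$ is a sum over $r\ge0$ of contractions with $\mathsf C^{\otimes r}$. Since the degrees are even, the reversed product is the same sum with $(-\mathsf C^t)^{\otimes r}$. The terms with $r=0$ cancel, and for $r\ge1$,
\[
\mathsf C^{\otimes r}-(-\mathsf C^t)^{\otimes r}=\sum_{i=1}^r\mathsf C^{\otimes(i-1)}\otimes\mathsf A\otimes(-\mathsf C^t)^{\otimes(r-i)}.
\]
For smooth kernels, use momentum conservation to eliminate the momentum of the $\mathsf A$-line. What remains is a Riemann sum over the other $r-1$ momenta, each restricted to the Fermi ball or to its complement. The summand is smooth in the external momenta. The sum therefore converges with all derivatives, and the limit inherits the invariances.
\end{proof}

\subsection{The operator bound}

\begin{definition}\label{def:network}
A \emph{network} consists of
\begin{itemize}
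\item a finite connected graph, with loops and multiple edges allowed, and a finite index set $I_x$ for each vertex $x$;
\item for each edge $\ell=xx'$, an $I_x\times I_{x'}$ matrix $G_\ell$ of operator norm at most $1$;
\item legs $h=1,\dots,m$, each attached to a vertex $x_h$ and carrying vectors $F_h(i)\in\KK$, $i\in I_{x_h}$, with $\sum_i|F_h(i)\rangle\langle F_h(i)|\le1$.
\end{itemize}
The \emph{degree} of a vertex is the number of legs and ends of edges at it. All degrees are required to be even. The tensor of the network is
\[
\sum_{\mathbf i\in\prod_xI_x}G(\mathbf i)\,F_1(i_{x_1})\otimes\dots\otimes F_m(i_{x_m}),\qquad G(\mathbf i)=\prod_{\ell=xx'}G_\ell(i_x,i_{x'}).
\]
For $K$ in the algebraic tensor power $\KK^{\otimes m}$, $m\ge2$, let $\nn K_{(n)}$ be the infimum of $\sum|t_i|$ over the finite decompositions $K=\sum t_iK_i$ into tensors of networks with at most $n$ vertices and all degrees at most $4$.
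\end{definition}

\begin{lemma}\label{lem:norm}
The following hold.
\begin{enumerate}[(i)]
\item $\nn K_{(n)}$ is invariant under permutations of the legs, and
\[
\nn{(A_1\otimes\dots\otimes A_m)K}_{(n)}\le\|A_1\|\cdots\|A_m\|\,\nn K_{(n)}.
\]
\item Suppose that $K''$ has at least two legs and is obtained by contracting $r\ge1$ legs of $K$ with $r$ legs of $K'$, using bilinear forms of norm at most $1$. Then $\nn{K''}_{(n+n')}\le\nn K_{(n)}\nn{K'}_{(n')}$.
\item For $m\in\{2,4\}$, $\nn{F_1\otimes\dots\otimes F_m}_{(1)}\le\prod\|F_i\|$. For $m=2$, $\nn K_{(1)}$ is at most the norm of $K$ as an integral operator.
\item If $\big\|\sum_zA_zA_z^*\big\|\le\gamma$ for a finite family of operators $A_z$, then
\[
\nn{\textstyle\sum_zA_z^{\otimes m}K_z}_{(n)}\le C\gamma^{m/2}\max_z\nn{K_z}_{(n)}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Item~(i) is clear. In~(ii), two legs contracted with a form $\mathsf B$ become an edge with matrix $\mathsf B(F(i),F'(i'))$, which has norm at most $1$. The degrees do not change. In~(iii), use a single vertex, together with the singular value decomposition for the second assertion.

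For~(iv), assume $\max_z\nn{K_z}_{(n)}<1$. There are finitely many shapes, meaning graphs with labeled legs, so at the price of a constant we may assume that all networks have the same shape. Scalars of modulus at most $1$ can be absorbed into a leg. Thus each $K_z$ is the mean of a random network tensor, and by convexity we may assume that it is a network tensor. Now take the disjoint unions over $z$ of the index sets, the direct sums of the edge matrices, and the leg vectors $\gamma^{-1/2}A_zF_{h,z}(i)$. This is a network. Since its graph is connected, only terms with the same $z$ at all vertices contribute. Its tensor is therefore $\gamma^{-m/2}\sum_zA_z^{\otimes m}K_z$.
\end{proof}

A \emph{marked network} is obtained from a network by deleting two legs and marking their vertices $x_{\rm in}$ and $x_{\rm out}$, which may coincide.

\begin{theorem}[Operator bound]\label{thm:network}
For a marked network with $m\ge0$ remaining legs, the operator
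\[
X=\sum_{\mathbf i}G(\mathbf i)\;\psi(F_1(i_{x_1}))\cdots\psi(F_m(i_{x_m}))\otimes|i_{x_{\rm out}}\rangle\langle i_{x_{\rm in}}|
\]
from $\Fock\otimes\ell^2(I_{x_{\rm in}})$ to $\Fock\otimes\ell^2(I_{x_{\rm out}})$ satisfies $\|X\|\le C$. The constant depends only on $m$ and on the number of vertices.
\end{theorem}

\begin{proof}
A \emph{branch} is a set of unmarked vertices joined to its complement by exactly one edge. Summing the degrees over a branch shows that it carries an odd number of legs. We prove $\|X\|\le C(h,m)$ for all marked networks whose branches have at most $h$ vertices. The proof is by induction on $h\ge0$ and, for fixed $h$, on $m$.

\medskip
\noindent\textbf{Step 1: Reordering.} Exchanging two adjacent fields turns $X$ into $-X+X'$, where in $X'$ these two legs are contracted with $\mathsf A$. This is a marked network with one more edge and two fewer legs. Adding an edge to a connected graph creates no branch, so $X'$ is bounded by induction on $m$. It therefore suffices to bound $X$ for one order of the fields, which we are free to choose.

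\medskip
\noindent\textbf{Step 2: Branches.} Consider a branch $B$ with $r$ legs, and call the end in $B$ of the joining edge its root. Fix the index $i$ at the other end of this edge, and sum over all indices in $B$. This gives an operator
\[
Y=\sum_jf(j)Z(j)
\]
on $\Fock$, where $j$ is the index of the root and $f$ is the $i$th row of the matrix of the joining edge. In particular $\|f\|_{\ell^2}\le1$.

Since $r$ is odd, the anticommutator of two products of $r$ fields is a sum of $r^2$ terms, in each of which one field from either product has been contracted with $\mathsf A$. Hence $YY^*+Y^*Y$ is a sum of $r^2$ terms
\[
\pm\sum_{j,j'}f(j)\overline{f(j')}\,X'(j,j').
\]
The marked network of $X'$ consists of $B$ and its conjugate copy, joined by one new edge, with the marks at the two roots.

A set of unmarked vertices that meets both copies has an outgoing edge inside each copy, because each copy is connected and contains a mark. Thus every branch of $X'$ lies in one copy and omits its root. It has at most $h-1$ vertices. By induction on $h$,
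\[
\|Y\|^2\le\|YY^*+Y^*Y\|\le r^2\,C(h-1,2r-2).
\]

\medskip
\noindent\textbf{Step 3: Ordering the other vertices.} We build a linearly ordered set of vertices, the \emph{core}, which begins with $x_{\rm in}$ and ends with $x_{\rm out}$. Every core vertex except the first will have an earlier neighbor, and every one except the last will have a later neighbor. Start with a simple path from $x_{\rm in}$ to $x_{\rm out}$.

Suppose that a connected component of the complement of the core is joined to the core by two edges. Choose a path through this component that uses these two edges and has distinct interior vertices. Let $x\le x'$ be its ends in the core. If $x<x'$, insert the interior vertices, in order, directly after $x$.

If $x=x'$, first replace $x$ by two consecutive copies joined by an edge with the identity matrix. The second copy takes the edges to later core vertices, the returning end of the path, and the mark $x_{\rm out}$ if present. The first copy keeps the rest. This does not change $X$, and we continue as before. The parity of core vertices will not be used.

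When the process stops, every component of the complement of the core is a branch.

\medskip
\noindent\textbf{Step 4: Factorization.} For a core vertex $x$ and $i\in I_x$, let $B_x(i)$ be the product of the fields, the loop factors and the branch operators $Y$ attached to $x$. By Step~2, $\|B_x(i)\|\le C$. Orient the edges between distinct core vertices from earlier to later. Treat the marks as an edge entering the first vertex and an edge leaving the last. Associate with $x$ the map
\[
\sum_{i\in I_x}B_x(i)\otimes|i,\dots,i\rangle\langle i,\dots,i|,
\]
which has one bra index for each incoming edge and one ket index for each outgoing edge. There is at least one of each, so its norm is $\max_i\|B_x(i)\|$.

Compose these maps in the order of the core. Insert each edge matrix between the maps of its two ends, and let every map act as the identity on the other tensor factors. The result is $X$ for one order of the fields, and its norm is at most $\prod_x\max_i\|B_x(i)\|\le C$.
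\end{proof}

From now on we omit the index $(n)$. It equals $1$ for the field polynomials that we start from, and it is additive under commutators. All commutators will have length bounded in terms of $M$, and so will $n$. We set $\nn W=\sum_{m\ge2}\nn{W^{(m)}}$, which ignores the constant term.

\begin{corollary}\label{cor:bounds}
Let $W,W'$ be field polynomials and let $\Phi\in\Fock$ be normalized.
\begin{enumerate}[(i)]
\item A tensor $K$ with two legs has operator norm at most $C\nn K$. The value of a network without legs is at most $C\min_x|I_x|$ in modulus.
\item $\nn{[W,W']}+D^{-1}|[W,W']^{(0)}|\le C\nn W\,\nn{W'}$.
\item $\|W-W^{(0)}\|\le CD\nn W$, and
\[
|\langle\Phi,W\Phi\rangle-W^{(0)}|\le C\nn W\,D^{1/2}\langle\Phi,\Nex\Phi\rangle^{1/2}.
\]
\item If every monomial of $W$ contains a creator and an annihilator of energy at least $\tau>0$, then $|\langle\Phi,W\Phi\rangle|\le C\tau^{-1}\nn W\,\langle\Phi,T\Phi\rangle$.
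\end{enumerate}
\end{corollary}

\begin{proof}
For~(i), apply Theorem~\ref{thm:network} with $m=0$. If there are no legs, put both marks at $x$ and take the trace. Item~(ii) follows from Lemmas~\ref{lem:wick} and~\ref{lem:norm}. For the constant term, contract all pairs but one, use~(i), and take a trace over $\KK_\Lambda$.

For~(iii) and~(iv), decompose each leg by the four projections onto creators or annihilators, of energy at least $\tau$ or less than $\tau$. The norm of each piece is at most that of the kernel. After a permutation that puts the creators first, its Wick product is an ordinary product. Expand its first and last legs in plane waves $u,u'\in\KK_\Lambda$. The piece becomes $\sum_{u,u'}\psi(u)X_{uu'}\psi(u')$, and by Theorem~\ref{thm:network} the operator-valued matrix $(X_{uu'})$ has norm at most $C\nn W$. Its matrix element between $\Phi$ and $\Phi'$ is thus at most
\[
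C\nn W\Big(\sum_u\|\psi(u)^*\Phi\|^2\Big)^{1/2}\Big(\sum_{u'}\|\psi(u')\Phi'\|^2\Big)^{1/2}.
\]
For unit vectors, both sums are at most $D$. Also, the first leg is a creator or the last is an annihilator, and the corresponding sum is at most the expectation of $\Nex$. This proves~(iii). In~(iv), we put a creator of energy at least $\tau$ first and such an annihilator last. Both sums are then at most $\tau^{-1}\langle\Phi,T\Phi\rangle$.
\end{proof}

\subsection{Localized norms}

Fix a number of scales $J\ge1$, and put $\eps_j=2^{-j}$ for $0\le j\le J$. For $j\ge1$ let $\chi_j(p)=\chi(\xi(p)/\eps_j)$. Then $\chi_k\chi_j=\chi_k$ for $0\le j<k$. From now on $L$ is sufficiently large, depending on $M$, $\Lambda$, $J$ and the exponents in use.

Choose $\ell\in[1,2]$ so that $L/(2^J\ell)$ is an integer. The nested grids $\mathcal Z_j=2^j\ell\,\ZZ^d/L\ZZ^d$ divide $\TT$ into cubes, which we label by a corner. For $z\in\mathcal Z_j$ let $w_{j,z}(x)=1+\eps_j\dist(x,z)$. For integers $a\ge d+1$ define
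\[
\nn K_{j,a}=\inf\Big\{\max_{z\in\mathcal Z_j}\nn{(w_{j,z}^a)^{\otimes m}K_z}:\ K=\sum_{z\in\mathcal Z_j}K_z\Big\},
\]
and put $\nn W_{j,a}=\sum_{m\ge2}\nn{W^{(m)}}_{j,a}$. Note that $\sum_zw_{j,z}^{-d-1}\le C$.

To commute weights with multipliers we use the periodic coordinates $y_i=\frac L{2\pi}(\zeta_i-1)$, where $\zeta_i=e^{2\pi\mathrm i(x_i-z_i)/L}$. Since $|y|$ is comparable to $\dist(x,z)$, the norm $\|w_{j,z}^aF\|$ is comparable to $\sum_{|\alpha|\le a}\eps_j^{|\alpha|}\|y^\alpha F\|$. For a multiplier $f$, let $\tau_if$ be its translate by $2\pi/L$ in the direction $i$, and let $\nabla_if=\frac L{2\pi}(\tau_if-f)$. Then $y_if=(\tau_if)y_i+\nabla_if$, and hence
\begin{equation}\label{eq:leibniz}
y^\alpha f=\sum_{\beta\le\alpha}\binom\alpha\beta(\tau^{\alpha-\beta}\nabla^\beta f)\,y^{\alpha-\beta},\qquad\|w_{j,z}^a\,f\,w_{j,z}^{-a}\|\le C\max_{|\beta|\le a}\eps_j^{|\beta|}\|\nabla^\beta f\|_\infty.
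\end{equation}

\begin{lemma}\label{lem:local}
The following hold for field polynomials $W,W'$.
\begin{enumerate}[(i)]
\item $\nn W\le C\nn W_{j,a}$.
\item $\nn{[W,W']}_{j,a}\le C\nn W_{j,a'}\nn{W'}_{j,a'}$, where $a'$ depends only on $a$, $d$ and the degrees.
\item Let $f(s)=\int g(t)e^{its}\dd t$ with $\int|g(t)|(1+|t|)^b\dd t<\infty$ for all $b$. Then $\nn{f(\omega/\eps_j)W}_{j,a}\le C_f\Lambda^C\nn W_{j,a}$.
\item If $W=\sum_\bp\Sigma(p)\,\wick{a_\bp^*a_\bp}$, then
\[
C^{-1}\nn W_{j,a}\le\max_{|\beta|\le a}\eps_j^{|\beta|}\|\nabla^\beta\Sigma\|_\infty\le C\nn W_{j,a+d+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We write $w_z=w_{j,z}$. Item~(i) is Lemma~\ref{lem:norm}(iv) with $A_z=w_z^{-a}$.

For~(ii), decompose $K=\sum K_z$ and $K'=\sum K'_{z'}$, and assign to $z$ the contractions of $K_z$ with $K'_{z'}$ given by Lemma~\ref{lem:wick}. Extract the weights $w_z^{-a'}$ and $w_{z'}^{-a'}$ from all legs. As $\mathsf A$ is local, the form on the $\mathsf A$-line then has norm at most $\sup w_z^{-a'}w_{z'}^{-a'}\le w_z(z')^{-a'}$. The forms on the other lines have norm at most $1$. Each remaining leg of $K'_{z'}$ costs $\sup w_z^aw_{z'}^{-a'}\le w_z(z')^a$. If $K'$ has degree $m'$ and $a'\ge am'+d+1$, the sum over $z'$ is bounded.

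For~(iii), note that $e^{it\omega/\eps_j}$ acts on each leg as the multiplier $e^{it\sigma\xi(p)/\eps_j}\chi(|p|/2\Lambda)$. Its derivatives of order $r$ are at most $C(\Lambda(1+|t|)/\eps_j)^r$. Apply~\eqref{eq:leibniz} and integrate over $t$.

For the first inequality in~(iv), write $\Sigma=\sum_z\Sigma\,\iden_z$, where $\iden_z$ is the indicator of the cube at $z$. Then use~\eqref{eq:leibniz} and Lemma~\ref{lem:norm}(iii). For the second, Corollary~\ref{cor:bounds}(i) gives
\[
\Sigma=\sum_zw_z^{-a-d-1}B_zw_z^{-a-d-1},\qquad\|B_z\|\le C\nn W_{j,a+d+1}.
\]
The operation $B\mapsto[y_i,B]\zeta_i^{-1}$ does not depend on $z$ and maps $\Sigma$ to $\nabla_i\Sigma$. Apply it to each term, with its own $z$. Since $|y|\le C\eps_j^{-1}w_z$, we obtain $\nabla^\beta\Sigma=\sum_zw_z^{-d-1}B_z'w_z^{-d-1}$ with $\|B'_z\|\le C\eps_j^{-|\beta|}\|B_z\|$. The norm of this sum is at most $C\max_z\|B_z'\|$.
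\end{proof}

The next lemma is the power counting. Up to powers of $J$, a quartic term is marginal and terms of higher degree are irrelevant.

\begin{lemma}[Change of scale]\label{lem:rescale}
For $0\le j<k\le J$ and a kernel $K$ of degree $m$,
\[
\nn{\chi_k^{\otimes m}K}_{k,a}\le CJ^{m/2}\Big(\frac{\eps_k}{\eps_j}\Big)^{m/2-1}\nn K_{j,a+d+1}.
\]
\end{lemma}

\begin{proof}
Let $R=\eps_j/\eps_k$. Fix $z'\in\mathcal Z_k$, and let $z$ run over the $R^d$ points of $\mathcal Z_j$ in the cube at $z'$. Put
\[
A_z=w_{k,z'}^a\,\chi_k\,w_{j,z}^{-a-d-1},\qquad B_z=A_zA_z^*.
\]
We claim that
\begin{equation}\label{eq:three}
\|B_z\|\le C/R,\qquad\Big\|\sum_zB_z\Big\|\le C,\qquad\sum_z\Tr B_z\le C\eps_k^{-d}.
\end{equation}
We have $w_{k,z'}\le Cw_{j,z}$, so $\sum_zw_{j,z}^{-2a-2d-2}\le Cw_{k,z'}^{-2a}$. The second bound then follows from~\eqref{eq:leibniz}.

Let $\mathsf P$ be the projection onto $\{|\xi|\le2\eps_k\}$. By the identity in~\eqref{eq:leibniz}, the operator norm and the Hilbert--Schmidt norm of $A_z$ are at most $C$ times those of $\mathsf Pw_{j,z}^{-d-1}$. The squared Hilbert--Schmidt norm of the latter is at most $C\eps_j^{-d}$, which gives the third bound.

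For the first bound, split the shell $\{|\xi|\le2\eps_k\}$ into $d$ sets according to which $|p_i|$ is largest. A line parallel to the $i$th axis contains at most $C\eps_kL$ points of $\TT^*$ in the $i$th set. If $F$ has its Fourier support in this set, Plancherel's theorem in the other variables and the Cauchy--Schwarz inequality give
\[
\sup_{x_i}\int|F|^2\dd x_\perp\le C\eps_k\|F\|^2.
\]
Since $\int\sup_{x_\perp}w_{j,z}^{-2d-2}\dd x_i\le C/\eps_j$, we get $\|w_{j,z}^{-d-1}\mathsf P\|^2\le C/R$. This proves~\eqref{eq:three}.

Next we partition the points $z$ into $R$ classes $\mathcal I$ such that
\begin{equation}\label{eq:color}
\Big\|\sum_{z\in\mathcal I}B_z\Big\|\le CJ/R\qquad\text{for every class}.
\end{equation}
Choose the class of each $z$ independently and uniformly. Let $E$ be the spectral projection of $\sum_zB_z$ for $(1/R,\infty)$. By~\eqref{eq:three} its rank is at most $C2^{(d+1)J}$, and by positivity
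\[
\Big\|\sum_{z\in\mathcal I}B_z\Big\|\le\Big\|\sum_{z\in\mathcal I}EB_zE\Big\|+\frac1R.
\]
We use the matrix Chernoff inequality~\cite[Thm.~1.1]{Tro}. If $X_z$ are independent random $r\times r$ matrices with $0\le X_z\le\mu$ and $\sum\mathbb EX_z\le\mu$, then $\mathbb P(\|\sum X_z\|\ge s\mu)\le r(\mathrm e/s)^s$ for $s\ge1$. Take $X_z=\iden_{\{z\in\mathcal I\}}EB_zE$ and $\mu=C/R$. With $s=CJ$, a union bound over the $R\le2^J$ classes shows that~\eqref{eq:color} holds with positive probability.

Finally, decompose $K=\sum K_z$ and assign to $z'$ the tensor $\chi_k^{\otimes m}\sum_zK_z$, summed over the cube at $z'$. After multiplication by $(w_{k,z'}^a)^{\otimes m}$ it equals
\[
\sum_{\mathcal I}\sum_{z\in\mathcal I}A_z^{\otimes m}\big[(w_{j,z}^{a+d+1})^{\otimes m}K_z\big].
\]
Lemma~\ref{lem:norm}(iv), applied to each class, gives the factor $CR(J/R)^{m/2}$.
\end{proof}

\subsection{The normal form}

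We write $\Theta$ for any quantity of the form $C(\Lambda J)^C$. We use three linear operations on isotropic field polynomials.

First, $\Gamma_k$ multiplies every leg of every kernel by $\chi_k$. Second, $\Pi_j=\chi(\omega/(\theta\eps_j))$, where $\theta=1/(8M^2)$.

Third, the quadratic part of an isotropic $W$ is $\sum_\bp\Sigma_L(p)\wick{a_\bp^*a_\bp}$, where $\Sigma_L$ converges with all derivatives to a radial function $\Sigma$. Let $\nu(W)$ be the value of $\Sigma$ on $\{|p|=1\}$, and define
\[
\cR W=W-W^{(0)}-\nu(W)(\cN_\Lambda-N),\qquad\cN_\Lambda=\sum_{|p|\le\Lambda}a_\bp^*a_\bp.
\]
Then $\Gamma_k\cR W$ is isotropic for $k\ge1$, and $\cR\Gamma_k\cR=\Gamma_k\cR$. The operation $\Pi_j$ commutes with $\Gamma_k$ and $\cR$. For $j<k$ we have $\Gamma_k\Gamma_j=\Gamma_k$ and $\Pi_k\Pi_j=\Pi_k$. Note that $\cN_\Lambda$ commutes with $T$ and with every isotropic field polynomial.

Start with $W_0=\lambda V_\Lambda$, and suppose that $W_j=\sum_{n=1}^M\lambda^nW_{j,n}$ has been defined for some $j<J$. For $S_j=\sum_{n=1}^M\lambda^nS_{j,n}$, expand
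\[
e^{-S_j}(T+W_j)e^{S_j}=T+[T,S_j]+W_j+X_j\mod\lambda^{M+1}.
\]
Here $X_j=\sum_{n=2}^M\lambda^nX_{j,n}$ collects the commutators of $W_j$ and of $[T,S_j]$ with at least one $S_j$. The coefficient $X_{j,n}$ involves only orders less than $n$, and $X_{j,1}=0$. We can therefore define recursively
\begin{equation}\label{eq:S}
S_{j,n}=-\frac{1-\Pi_j}\omega\,(W_{j,n}+X_{j,n}).
\end{equation}
With $Y_j=\Pi_j(W_j+X_j)$, this gives
\begin{equation}\label{eq:step}
e^{-S_j}(T+W_j)e^{S_j}=T+Y_j^{(0)}+\nu(Y_j)(\cN_\Lambda-N)+Q_j+W_{j+1}\mod\lambda^{M+1},
\end{equation}
where we define
\[
W_{j+1}=\Gamma_{j+1}\cR Y_j,\qquad Q_j=(1-\Gamma_{j+1})\cR Y_j.
\]
By induction, the coefficients of $W_j$, $X_j$ and $S_j$ are isotropic. Those of $W_j$ and $X_j$ are self-adjoint, and those of $S_j$ are anti-self-adjoint. Thus
\[
U=e^{S_0}e^{S_1}\cdots e^{S_{J-1}}
\]
is unitary and commutes with every $\cN_s$.

\begin{lemma}[Bounds on the flow]\label{lem:flow}
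For $1\le n\le M$, every $a\ge d+1$, and all $j$ for which the terms are defined,
\[
\nn{W_{j,n}}_{j,a}+\nn{X_{j,n}}_{j,a}\le\Theta\eps_j,\qquad\nn{S_{j,n}}_{j,a}\le\Theta.
\]
Moreover $\nn{[T,S_{j,n}]}_{j,a}\le\Theta\eps_j$, $\nn{Q_{j,n}}\le\Theta\eps_j$ and $|\nu(Y_{j,n})|\le\Theta\eps_j$.
\end{lemma}

\begin{proof}
Let $\varphi_x$ be the integral kernel of $\chi_0$, centered at $x$. Then
\[
V_\Lambda=\frac12\sum_{s,s'}\iint v_L(x-x')\,a_s^*(\varphi_x)a_{s'}^*(\varphi_{x'})a_{s'}(\varphi_{x'})a_s(\varphi_x)\dd x\dd x'.
\]
Assign to $z\in\mathcal Z_0$ the part of the integral with $x$ in the cube at $z$. Since $\|w_{0,z}^a\varphi_x\|\le C\Lambda^{d/2}w_{0,z}(x)^a$ and $v$ decays rapidly, Wick ordering and Lemma~\ref{lem:norm}(iii) give $\nn{V_\Lambda}_{0,a}\le\Theta$.

We now argue by induction on $n$, for all $j$ and $a$ simultaneously. The bound on $X_{j,n}$ follows from the lower orders and Lemma~\ref{lem:local}(ii), because each of its terms contains exactly one factor $W_j$ or $[T,S_j]$.

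To bound $W_{k,n}$ for $k\ge1$, we solve the linear part of the recursion. The relations between $\Gamma_k$, $\Pi_j$ and $\cR$ give
\begin{equation}\label{eq:telescope}
W_k=\Pi_{k-1}\Gamma_k\cR\Big(W_0+\sum_{j<k}X_j\Big).
\end{equation}
There are at most $J+1$ terms, and $\Pi_{k-1}$ is controlled by Lemma~\ref{lem:local}(iii) at scale $k$. It therefore suffices to prove the following. If $j<k$ and $B$ is isotropic with $\nn B_{j,a}\le\Theta\eps_j$ for all $a$, then $\nn{\Gamma_k\cR B}_{k,a}\le\Theta\eps_k$ for all $a$.

For the kernels of degree at least $4$ this is Lemma~\ref{lem:rescale}. Let $\Sigma_L\to\Sigma$ be the multiplier of the quadratic part of $B$. Lemma~\ref{lem:local}(iv) and the limit $L\to\infty$ give $|\partial^\beta\Sigma|\le\Theta\eps_j^{1-|\beta|}$. As $\Sigma$ is radial, $|\Sigma-\nu(B)|\le\Theta\eps_k$ on the support of $\chi_k$. Also $\eps_j^{1-|\beta|}\le\eps_k^{1-|\beta|}$ for $|\beta|\ge1$. Hence
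\[
\big|\partial^\beta\big(\chi_k^2\,(\Sigma-\nu(B))\big)\big|\le\Theta\eps_k^{1-|\beta|}\qquad\text{for all }\beta.
\]
For $|\beta|\le a$ and large $L$, the same holds with $\Sigma_L$ in place of $\Sigma$. Lemma~\ref{lem:local}(iv) now gives the bound on $W_{k,n}$.

The function $(1-\chi(s/\theta))/s$ satisfies the hypothesis of Lemma~\ref{lem:local}(iii), since it lies in $L^2$ and all its derivatives of positive order lie in $L^1$. So~\eqref{eq:S} gives the bounds on $S_{j,n}$ and on $[T,S_{j,n}]=-(1-\Pi_j)(W_{j,n}+X_{j,n})$. This closes the induction. The last two bounds follow from Lemma~\ref{lem:local}(i), (iii), (iv) and $\nn{\cN_\Lambda}\le C$.
\end{proof}

Since the induction is on the order and not on the scale, no factor $C^J$ appears. We also need the following consequence. Let $B$ be a field polynomial and let $U'=e^{S_k}\cdots e^{S_{J-1}}$. Then, for $0\le\lambda\le1$,
\begin{equation}\label{eq:taylor}
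\begin{gathered}
\Big\|U'^*BU'-B-\sum_{n=1}^M\lambda^nB_n\Big\|\le\Theta\lambda^{M+1}\nn B\,L^d,\\
\nn{B_n}+L^{-d}|B_n^{(0)}|\le\Theta\nn B.
\end{gathered}
\end{equation}
Here $B_n$ is a linear combination, with coefficients of modulus at most $1$, of at most $CJ^n$ nested commutators of $B$ with the $S_{j,n'}$. To see this, conjugate with one factor at a time and use
\begin{equation}\label{eq:duhamel}
\Big\|e^{-S}Be^S-\sum_{r\le M}\frac{(-1)^r}{r!}\ad_S^rB\Big\|\le\|\ad_S^{M+1}B\|.
\end{equation}
After each step discard the terms of order above $M$. They are bounded by Corollary~\ref{cor:bounds}(ii), (iii), and the later unitaries preserve their norms.

The terms $Q_j$ are still acted on by the later unitaries. Let
\[
\widetilde Q_j=\sum_{n=1}^M\lambda^n\widetilde Q_{j,n}
\]
be the Taylor polynomial of $U'^*Q_jU'$, where $U'=e^{S_{j+1}}\cdots e^{S_{J-1}}$.

\begin{lemma}\label{lem:support}
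We have $\nn{\widetilde Q_{j,n}}\le\Theta\eps_j$. Every monomial of $\widetilde Q_{j,n}$ contains a creator and an annihilator of energy at least $c\eps_j$, where $c=c(M)>0$.
\end{lemma}

\begin{proof}
The first assertion follows from~\eqref{eq:taylor} and Lemma~\ref{lem:flow}.

A monomial of $Q_j$ has $|\omega|\le\theta\eps_j$, and it has a leg on which $\chi_{j+1}\ne1$. This leg has energy at least $\eps_j/4$, so $\min\omega_\pm\ge\eps_j/4-\theta\eps_j$.

For $k>j$, the frequencies of $W_k$ are at most $\theta\eps_j$ in modulus. By induction on $n$, those of $S_{k,n}$ are at most $n\theta\eps_j$. Hence all the nested commutators that make up $\widetilde Q_j$, including the intermediate ones, have $|\omega|\le M\theta\eps_j$.

In the Wick expansion of a product of two monomials, all creators of the left factor and all annihilators of the right factor survive. After a commutator, the new $\max\omega_\pm$ is therefore at least the old $\min\omega_\pm$. So $\min\omega_\pm$ decreases by at most $M\theta\eps_j$. There are fewer than $M$ commutators, and thus in the end
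\[
\min\omega_\pm\ge\eps_j/4-M^2\theta\eps_j=\eps_j/8.
\]
Since the degree is bounded in terms of $M$, the claim follows.
\end{proof}

Put $P(\lambda)=E_L(0)+\sum_{j<J}Y_j^{(0)}=\sum_{n=0}^MP_n\lambda^n$ and $\nu(\lambda)=\sum_{j<J}\nu(Y_j)$.

\begin{theorem}[Normal form]\label{thm:normal}
For $0\le\lambda\le1$, we have on $\Hil^N$
\begin{equation}\label{eq:normal}
U^*H_\Lambda U=P(\lambda)+T+\nu(\lambda)(\cN_\Lambda-N)+\sum_{j<J}\widetilde Q_j+W_J+\mathcal E,
\end{equation}
with $\|\mathcal E\|\le\Theta\lambda^{M+1}L^d$. Consequently
\begin{equation}\label{eq:twosided}
\pm\big(U^*H_\Lambda U-P(\lambda)-T\big)\le\Theta\lambda\,T+\Theta\big(\lambda^{M+1}+2^{-J}\big)L^d.
\end{equation}
\end{theorem}

\begin{proof}
Apply~\eqref{eq:step} for $j=0,\dots,J-1$. By~\eqref{eq:duhamel}, which also holds for $B=T$, together with Lemma~\ref{lem:flow} and Corollary~\ref{cor:bounds}, the error in each step has norm at most $\Theta\lambda^{M+1}L^d$. By~\eqref{eq:taylor}, the same is true of the error made in replacing $U'^*Q_jU'$ by $\widetilde Q_j$. This proves~\eqref{eq:normal}.

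On $\Hil^N$ we have $0\le N-\cN_\Lambda\le T$, and $|\nu(\lambda)|\le\Theta\lambda$. Lemma~\ref{lem:support} and Corollary~\ref{cor:bounds}(iv) give $\pm\widetilde Q_j\le\Theta\lambda T$. Finally $W_J$ has no constant term, so $\|W_J\|\le\Theta2^{-J}L^d$ by Corollary~\ref{cor:bounds}(iii).
\end{proof}

\subsection{Identification of the coefficients}

\begin{lemma}\label{lem:identify}
For $2^{-J}\le\eta\le1$, $0\le n\le M$ and every $b$,
\[
|P_n-E^\eta_{L,n}|\le\big(\Theta\eta+C\eta^{1-M}\Lambda^{-b}\big)L^d.
\]
\end{lemma}

\begin{proof}
Replacing $V$ by $V_\Lambda$ in~\eqref{eq:goldstone} multiplies each line by $\chi_0^2$. By~\eqref{eq:summand}, this changes $E^\eta_{L,n}$ by at most $C\eta^{1-M}\Lambda^{-b}L^d$.

It remains to study the eigenvalue of $H_\Lambda+\eta\Nex$ that continues the one of $\PF$. We may restrict to the finite-dimensional invariant subspace of $\Hil^N$ on which $\cN_\Lambda=N$. There $\Nex$ is a field polynomial with $\nn\Nex\le C$. By~\eqref{eq:normal} and~\eqref{eq:taylor},
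\[
U^*(H_\Lambda+\eta\Nex)U=P(\lambda)+T+\eta\Nex+\sum_j\widetilde Q_j+Z\mod\lambda^{M+1},
\]
where $Z=W_J+\eta(U^*\Nex U-\Nex)$. The Taylor coefficients of $Z$ satisfy $Z_0=0$ and $\nn{Z_n}+L^{-d}|Z_n^{(0)}|\le\Theta\eta$.

We compute the eigenvalue by the exponential ansatz of Coester and K\"ummel~\cite{CK}. We look for a formal eigenvector $e^A\PF$, where $A=\sum_{n\ge1}\lambda^nA_n$ conserves the particle number and contains only creators. Then $[T+\eta\Nex,A]=\omega_\eta A$, where $\omega_\eta=\sum_i(|\xi(p_i)|+\eta)$, and this commutes with $A$. Put
\[
B=e^{-A}\Big(\sum_j\widetilde Q_j+Z\Big)e^A=\sum_{n\ge1}\lambda^nB_n,
\]
and let $B_n^{\rm cr}$ be the sum of the nonconstant monomials of $B_n$ without annihilators. The coefficient $B_n$ involves only $A_1,\dots,A_{n-1}$. The eigenvalue equation is solved, modulo $\lambda^{M+1}$, by $A_n=-\omega_\eta^{-1}B_n^{\rm cr}$, with eigenvalue $P(\lambda)+\sum_n\lambda^nB_n^{(0)}$. Since the unperturbed eigenvalue is simple, this is the Taylor expansion we are looking for.

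We claim that
\begin{equation}\label{eq:cc}
\nn{B_n^{\rm cr}}+L^{-d}|B_n^{(0)}|\le\Theta\eta.
\end{equation}
Suppose this holds for the orders $n'<n$. Write $\omega_\eta^{-1}=\int_0^\infty\prod_ie^{-t(|\xi(p_i)|+\eta)}\dd t$. Lemma~\ref{lem:norm}(i) then gives $\nn{A_{n'}}\le\Theta$. If one leg of $A_{n'}$ is projected onto energies at least $c\eps_j$, the same formula improves the bound to $\Theta\eta/\eps_j$.

The terms of $B_n$ that come from $Z$ satisfy~\eqref{eq:cc} by Corollary~\ref{cor:bounds}(ii). In the terms that come from $\widetilde Q_j$, only annihilators of $\widetilde Q_j$ are contracted. Its creators survive, so there is no constant term. Decompose the legs of $\widetilde Q_j$ as in the proof of Corollary~\ref{cor:bounds}(iv). A contribution to $B_n^{\rm cr}$ has all annihilators contracted, and by Lemma~\ref{lem:support} one of them has energy at least $c\eps_j$. The factor $A_{n'}$ contracted with it obeys the improved bound. The contribution is thus at most $\Theta\eps_j\cdot\Theta\eta/\eps_j$. Summing over $j$ proves~\eqref{eq:cc}, and with it the lemma.
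\end{proof}

\subsection{Proof of the main theorems}

The following observation removes the dependence of the coefficients on the cutoffs.

\begin{lemma}\label{lem:poly}
Let $\mathcal A(\lambda)\subset\CC$ be nonempty sets. Suppose that for every $t\in(0,t_0]$ there is a polynomial $\pi_t$ of degree at most $M$ such that
\[
|z-\pi_t(\lambda)|\le Ct^{M+1/2}\qquad\text{for all }0<\lambda\le t,\ z\in\mathcal A(\lambda).
\]
Then $\pi_t$ converges to a polynomial $\pi$ as $t\to0$, and $|z-\pi(\lambda)|\le C'\lambda^{M+1/2}$ for $0<\lambda\le t_0$ and $z\in\mathcal A(\lambda)$.
\end{lemma}

\begin{proof}
For $t/2\le t'\le t$ we have $|\pi_t-\pi_{t'}|\le2Ct^{M+1/2}$ on $(0,t/2]$. By scaling and the equivalence of norms on polynomials of degree at most $M$, the $n$th coefficients differ by at most $C't^{M+1/2-n}$. Summing over dyadic values of $t$ gives convergence at this rate. Now take $t=\lambda$.
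\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $0<\delta\le1/4$. For small $t>0$, choose
\[
\eta=t^{M+1},\qquad J=\lceil\log_2(1/\eta)\rceil,\qquad\Lambda=t^{-\delta'}.
\]
We fix $\delta'>0$ so small that the finitely many quantities $\Theta$ used below are at most $t^{-\delta}$ for small $t$. We then fix $b$ so large that $\Lambda^{-b}\le\eta^M$.

Let $0<\lambda\le t$, so that $\Theta\lambda\le1/2$. Lemma~\ref{lem:UV} and~\eqref{eq:twosided}, applied to the trial state $U\PF$, give
\[
E_L(\lambda)\le P(\lambda)+Ct^{M+1/2}L^d.
\]
If $\Psi$ is a normalized ground state and $\Phi=U^*\Psi$, they also give
\[
E_L(\lambda)\ge P(\lambda)+\tfrac12\langle\Phi,T\Phi\rangle-Ct^{M+1/2}L^d.
\]
Therefore
\begin{equation}\label{eq:final}
|E_L(\lambda)-P(\lambda)|+\langle\Phi,T\Phi\rangle\le Ct^{M+1/2}L^d.
\end{equation}

Let $\mathcal A(\lambda)$ be the set of limit points of $L^{-d}E_L(\lambda)$. By~\eqref{eq:final} and Lemma~\ref{lem:identify}, the hypothesis of Lemma~\ref{lem:poly} holds with $\pi_t(\lambda)=\sum_{n\le M}g_n(t^{M+1})\lambda^n$. Hence the limits $e_n$ exist for $n\le M$, and~\eqref{eq:main} holds for small $\lambda$ with the error $C\lambda^{M+1/2}$. Using this with $M+1$ in place of $M$ gives the stated error. For $\lambda$ bounded away from zero, \eqref{eq:main} follows from $0\le E_L(\lambda)\le CL^d$.
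\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:states}]
We keep the notation of the preceding proof. For fixed $\tau\in(0,1)$ and large $L$, at most $C\tau L^d$ modes have $|\xi|\le\tau$. Taking $\tau=t^{M/2}$ and using~\eqref{eq:final}, we find
\begin{equation}\label{eq:few}
\langle\Phi,\Nex\Phi\rangle\le\tau^{-1}\langle\Phi,T\Phi\rangle+C\tau L^d\le Ct^{M/2}L^d.
\end{equation}
The operator $|\cN_s-N/q|$ commutes with $U$ and is at most $\Nex$. This proves~(ii), with $t=\lambda$ and $M>2r$.

For any field polynomial $B$, we obtain from~\eqref{eq:taylor}, \eqref{eq:few} and Corollary~\ref{cor:bounds}(iii) that
\begin{equation}\label{eq:observable}
\Big|\langle\Psi,B\Psi\rangle-B^{(0)}-\sum_{n=1}^M\lambda^nB_n^{(0)}\Big|\le\Theta\nn B\,t^{M/4}L^d.
\end{equation}

For~(i), take $t=\lambda$. The modes with $|p|>\Lambda$ are not affected by $U$, so their total occupation is at most $Ct^{M/2}L^d$ by~\eqref{eq:few}. Hence at most $C\lambda^{M/2-2}L^d$ of them violate the inequality in~(i).

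Let $\mathcal I$ be the set of the violating modes with $|p|\le\Lambda$, and put $B=\sum_{\bp\in\mathcal I}c_\bp^*c_\bp$. Then $\nn B\le C$ and $\langle\Psi,B\Psi\rangle\ge\lambda^{2-\kappa}|\mathcal I|$. We have $B^{(0)}=B_1^{(0)}=0$, since $\|c_\bp U\PF\|^2$ vanishes to second order at $\lambda=0$.

The kernel of a single $c_\bp^*c_\bp$ is the antisymmetrization of the tensor of a one-vertex network whose index set has one element. Its contribution to $B_n^{(0)}$ is a linear combination of networks without legs that contain this vertex. By Corollary~\ref{cor:bounds}(i) and Lemma~\ref{lem:flow}, this contribution is at most $\Theta$. Thus~\eqref{eq:observable} gives
\[
\lambda^{2-\kappa}|\mathcal I|\le\Theta\lambda^2|\mathcal I|+\Theta\lambda^{M/4}L^d.
\]
Choosing $\delta<\kappa$ and $M>4(r+3)$ proves~(i).

For~(iii), note that $O$ is a smooth field polynomial once $\Lambda$ is large, and that $\nn O\le\Theta$ by the argument used for $V_\Lambda$. If $O$ has degree above $4$, a rank-one tensor is represented by a chain of vertices with one-element index sets. By Lemma~\ref{lem:wick}, the numbers $L^{-d}O_n^{(0)}$ converge as $L\to\infty$, and they are at most $\Theta$ in modulus.

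Given $M'$, use~\eqref{eq:observable} with $M=4M'+4$, and drop the terms with $n>M'$. The total error per unit volume is at most $Ct^{M'+1/2}$. Apply Lemma~\ref{lem:poly}, with $M'$ in place of $M$, to the set of limit points of $L^{-d}\langle\Psi,O\Psi\rangle$ along all sequences of ground states. The resulting coefficients do not depend on $M'$, by the uniqueness of asymptotic expansions. Since $\|O\|\le CL^d$, we conclude as for the energy.
\end{proof}

\appendix

\section{Removal of the ultraviolet cutoff}\label{sec:UV}

We prove Lemma~\ref{lem:UV}. This is the only place where $v\ge0$ is needed. In this appendix $\mathsf E_n$ is the ground-state energy of $H$ on $\Hil^n$, and $\mu_n=\mathsf E_n-\mathsf E_{n-1}$.

\medskip
\noindent\textbf{Step 1: The chemical potential.} We show that $\mu_n\le\bar\mu$ for $1\le n\le N$, with a constant $\bar\mu>0$ independent of $L$ and $\lambda$. Clearly $\mu_1=0$. For $n\ge2$, let $\Phi$ be a normalized ground state in $\Hil^{n-1}$, and put $H'=H-\mathsf E_{n-1}$. Then
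\[
\langle a_\bp^*\Phi,H'a_\bp^*\Phi\rangle=\langle\Phi,\{a_\bp,[H,a_\bp^*]\}\Phi\rangle+\langle a_\bp\Phi,H'a_\bp\Phi\rangle.
\]
The first term on the right is at most $|p|^2+2\|\hat v\|_\infty N/L^d$. The last term is at least $-\mu_{n-1}\|a_\bp\Phi\|^2$. Its sum over all modes equals $-\langle\Phi,(H+\lambda V)\Phi\rangle\le0$. Hence its sum over any set of modes is at most $(\mu_{n-1})_+N$.

Sum the identity over $3N$ modes with $|p|\le C$. Since $\sum\|a_\bp^*\Phi\|^2\ge2N$ for these modes, we get $(\mu_n)_+\le C+\frac12(\mu_{n-1})_+$. This proves the claim.

\medskip
\noindent\textbf{Step 2: The inequality $H_\Lambda\ge\mathsf E_N$.} We localize in momentum, as in~\cite[Appendix]{HLS}. Given an $N$-particle state, apply the isometry $f\mapsto\chi_0f\oplus(1-\chi_0^2)^{1/2}f$ to each particle and trace out the second summand. The new state has at most $N$ particles, and its one- and two-particle density matrices are the old ones conjugated by $\chi_0$.

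By Step~1, $H+\bar\mu(N-\cN)\ge\mathsf E_N$ on such states. Hence, on $\Hil^N$,
\[
\mathsf E_N\le\sum_j\Big(\chi_0^2|p|^2+\bar\mu(1-\chi_0^2)\Big)_j+\lambda V_\Lambda\le H_\Lambda,
\]
provided $\Lambda^2\ge4\bar\mu$.

\medskip
\noindent\textbf{Step 3: Local particle numbers.} Let $\Psi$ be a normalized ground state in $\Hil^N$. It is smooth by elliptic regularity. For $k\le N$, regard $\Psi_k=\sqrt{N!/(N-k)!}\;\Psi$ as a function of $X=(x_1,\dots,x_k)$ with values in $(\CC^q)^{\otimes k}\otimes\Hil^{N-k}$. It satisfies
\begin{equation}\label{eq:eigen}
\big(-\Delta_X+\mathcal U(X)+H|_{\Hil^{N-k}}-\mathsf E_N\big)\Psi_k=0,\qquad\mathcal U=\lambda\sum_{i\le k}\sum_{j>i}v_L(x_i-x_j).
\end{equation}
Here $\mathcal U\ge0$, and $H|_{\Hil^{N-k}}-\mathsf E_N\ge-k\bar\mu$ by Step~1.

Let $n_z$ be the number of particles in the unit cube centered at $z$, and put $m_k=\sup_z\langle\Psi,n_z^k\Psi\rangle\le N^k$. We show that $m_k\le C_k$. In this step $C$ does not depend on $k$.

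Put $\vartheta(x)=e^{-\dist(x,z)}$ and $h(X)=\prod_{i\le k}\vartheta(x_i)$. Testing~\eqref{eq:eigen} with $h^2\Psi_k$ gives
\[
\|\nabla_X(h\Psi_k)\|^2\le k(1+\bar\mu)\|h\Psi_k\|^2.
\]
The function $h\Psi_k$ is antisymmetric in its $k$ variables. After normalization, its one-particle density matrix $\gamma$ therefore satisfies $0\le\gamma\le1$ and $\Tr(-\Delta\gamma)\le Ck$. Splitting the momenta at $|p|=R=k^{1/(d+2)}$, we obtain
\[
\Tr(\vartheta\gamma)\le CR^d+CkR^{-2}\le k\,b_k,\qquad b_k=Ck^{-2/(d+2)}.
\]
By Markov's inequality and the inequality of arithmetic and geometric means, $h\le(2b_k)^k$ on a set that carries at least half of $\|h\Psi_k\|^2$. Thus
\[
\|h\Psi_k\|^2\le2(2b_k)^k\int h\|\Psi_k\|^2\dd X\le2(2b_k)^k\Big\langle\Psi,\Big(\sum_j\vartheta(x_j)\Big)^k\Psi\Big\rangle\le2(Cb_k)^km_k,
\]
where the last step is Minkowski's inequality.

On the other hand,
\[
\|h\Psi_k\|^2\ge C^{-k}\langle\Psi,n_z(n_z-1)\cdots(n_z-k+1)\Psi\rangle,
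\]
and $n^k\le2^kn(n-1)\cdots(n-k+1)+(2k)^k$ for all integers $n\ge0$. Taking the supremum over $z$ gives $m_k\le(2k)^k+2(Cb_k)^km_k$. Since $b_k\to0$, this bounds $m_k$ for all large $k$. H\"older's inequality covers the remaining $k$.

\medskip
\noindent\textbf{Step 4: Smoothness.} Let $A_{k,s}$ be the supremum of $\|\Psi_k\|_{H^s(\mathcal Q)}^2$ over the unit cubes $\mathcal Q\subset\TT^k$. H\"older's inequality gives $A_{k,0}\le m_k$.

Apply $\partial_X^\alpha$ to~\eqref{eq:eigen}, with $|\alpha|\le s$, and test with $\zeta^2\partial^\alpha\Psi_k$, where $\zeta$ is a smooth cutoff on the unit scale. The term containing $\mathcal U$ itself is nonnegative and can be dropped. The other terms contain derivatives of $\mathcal U$, and
\[
|\partial^\beta\mathcal U|\le C_{k,\beta}\Big(1+\sum_{i\le k<j}\big(1+\dist(x_i,x_j)\big)^{-d-1}\Big).
\]
The expectation of a one-body potential $\sum_{j>k}\phi(x_j)$ in $\partial^\alpha\Psi_k(X)$ equals $\int\phi(y)\|\partial_X^\alpha\Psi_{k+1}(X,y)\|^2\dd y$. The Cauchy--Schwarz inequality therefore gives
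\[
A_{k,s+1}\le C_{k,s}\,(A_{k,s}+A_{k+1,s}).
\]
By induction on $s$ and the Sobolev embedding, every derivative of $\Psi_2$ is bounded, uniformly in $X$, $\lambda$ and large $L$.

The convolution kernel of $\chi_0\otimes\chi_0$ lives on the scale $1/\Lambda$, has integral one, and has vanishing higher moments. Taylor's formula thus gives $\sup_X\|(1-\chi_0\otimes\chi_0)\Psi_2(X)\|\le C\Lambda^{-b}$ for every $b$. Consequently
\[
|\langle\Psi,(V-V_\Lambda)\Psi\rangle|\le\frac12\int v_L(x_1-x_2)\,\Big|\|\Psi_2\|^2-\|(\chi_0\otimes\chi_0)\Psi_2\|^2\Big|\dd X\le C\Lambda^{-b}L^d.
\]
This completes the proof of Lemma~\ref{lem:UV}.\qed

\end{document}
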